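\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\let\le\leqslant
\let\ge\geqslant
\let\phi\varphi
\let\epsilon\varepsilon
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BF}{{\mathbb{F}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BR}{{\mathbb{R}}}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Ex}[equation]{Example}
\newenvironment{Proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\par\medskip}

\begin{document}

\title{Counting preperiodic points and their Galois orbits\\ for non-isotrivial polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
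\maketitle

\begin{abstract}
Let $f$ be any non-isotrivial polynomial of degree $d\ge2$ over a function field of characteristic zero. We prove that its preperiodic points of degree at most $D$ form $O((\log D)^\kappa)$ Galois orbits, where $\kappa$ depends only on~$d$. The number of these points is therefore $D^{1+o(1)}$. We also prove that $f^n(z)-z$, which has degree~$d^n$, has only $O(n^\kappa)$ distinct irreducible factors. The results apply in particular to every complex polynomial that is not conjugate to one with algebraic coefficients, over any finitely generated field of definition.
\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}
\label{Intro}

Preperiodic points are the dynamical counterpart of torsion points, and one expects the Galois group to permute them with very few orbits. A basic test of this expectation is to count the preperiodic points of degree at most $D$ over a field of definition. For a power map over $\BQ$ there are about $D^2$ of them, and for a flexible Latt\`es map about~$D^{3/2}$. For a polynomial that does not come from an algebraic group the exponent should be~$1$, which is the least possible. This article determines the exponent for all non-isotrivial polynomials in characteristic zero.

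\medskip
For the family $z^d+c$ the answer follows from the irreducibility theorems for dynatomic curves of Bousch \cite{Bousch}, Lau-Schleicher \cite{LauSchleicher}, Morton \cite{Morton} and Gao \cite{Gao}, which are collected in Doyle-Poonen \cite[Thm.~2.1]{DoylePoonen}. Their proofs depend on special features of the family, such as the simplicity of its bifurcations. Much less is known for an arbitrary family. Benedetto \cite{Benedetto2005} and Baker \cite{Baker} showed that a given function field contains only finitely many preperiodic points. Recently Ji-Xie \cite{JiXie} proved that the gonality of the dynatomic curves tends to infinity in every non-isotrivial complex one-parameter family. This gives finiteness for each~$D$, but no rate of growth. In arithmetic settings, Dinh-Yap \cite{DinhYap} proved that most points of period $n$ have degree at least $\lambda^n$ for some $\lambda>1$, and Boxall-Jones-Schmidt \cite{BJS} bounded the number of irreducible factors of $f^n(z)-f^n(\alpha)$, for wandering~$\alpha$, by $O(d^{(3/4+\epsilon)n})$. We are not aware of any earlier bound for the number of irreducible factors of $f^n(z)-z$ that holds in all non-isotrivial families and is subexponential in~$n$.

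Our main result is Theorem \ref{Main}. It says that a finite Galois stable set $S$ of bounded total canonical height consists of at most $(\log|S|)^{O(1)}$ Galois orbits. For preperiodic points it gives the bounds in the abstract (see Corollaries \ref{Count} and \ref{Factors}), and it shows that almost all points of period $n$ have degree at least $d^n/n^{O(1)}$. It applies equally to any fixed polynomial expression in iterates of~$f$ (see Corollary \ref{Lacunary}). Nothing is assumed about the critical orbits or the type of bad reduction.

To count the orbits we bound the dimension of the space of Galois invariant functions $a$ on $S$ with constant values. To such a function we attach the first non-vanishing power sum $m_N=\sum_{x\in S}a(x)x^N$, which lies in the ground field. At a place of bad reduction the differential $\sum a(x)\,dz/(z-x)$ defines an integer valued flow of total strength $N$ on the tree of~$f$ (see Section \ref{Flow}). Unless $m_N$ is very small at that place, the flow must stay close to $N$ times the equilibrium measure. But on a fixed proportion of the $j$-th level of the tree, the mass of an edge is a bounded multiple of~$d^{-j}$. Integrality then forces $N/d^j$ to be close to a fraction with small denominator for all but boundedly many~$j$ (see Theorem \ref{Local}). By the product formula $m_N$ cannot be very small at all bad places. Hence $N$ has an expansion in powers of $d$ with boundedly many terms, and such integers are rare.

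Several ingredients have predecessors. Linear algebra on power sums of roots is a standard tool for factoring polynomials, see van Hoeij \cite{vanHoeij}, and Ruppert \cite{Ruppert} detected factors by logarithmic differentials. Benedetto \cite{Benedetto2005}, \cite{Benedetto2007} played the splitting of the filled Julia set at a bad place against the product formula. The tree is that of DeMarco-McMullen \cite{DeMarcoMcMullen}, in its non-archimedean form. Auxiliary functions built from Galois orbits and expanded at infinity appear in Dimitrov \cite{Dimitrov} and, in dynamics, in Habegger-Schmidt \cite{HabeggerSchmidt}. The convexity argument in Section \ref{Estimate} is modelled on the square function estimates for martingales of Burkholder \cite{Burkholder}. Our proofs use no results from these works and are self-contained.

\medskip
The article leaves several questions open. First, our exponent $\kappa$ is very large, while the true order of the number of orbits is presumably $(\log D)^2$ (see Remark \ref{Exponent}). Does the $n$-th dynatomic polynomial have a bounded number of irreducible factors?

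Second, we use in an essential way that $\infty$ is totally invariant. Do the same bounds hold for all non-isotrivial rational maps other than Latt\`es maps?

Third, we need all residue characteristics to be zero (see Proposition \ref{Conserve}). What remains true over number fields, or in characteristic $p>d$?

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\bigskip\bigskip
\noindent{\bf\Large Part I: Galois orbits}

\section{Heights}
\label{Heights}

Throughout we fix an integer $d\ge2$ and write $f^n$ for the $n$-th iterate of~$f$. We call $f$ \emph{normalized} if it has the form
$$f(z)=z^d+c_2z^{d-2}+\ldots+c_d.$$
In characteristic zero every polynomial of degree $d$ is affinely conjugate to a normalized one over a finite extension.

Let $k$ be an algebraically closed field of characteristic zero. By a \emph{valued field over~$k$} we will mean an algebraically closed field $F\supset k$ with a non-archimedean absolute value which is trivial on $k$ and satisfies $|F^\times|=\BR_{>0}$. Its residue field has characteristic zero. For a normalized $f\in F[z]$, a point $x\in F$, and a finite subset $S\subset F$ we set
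$$\rho:=\max_i\frac{\log^+|c_i|}{i},\qquad
G(x):=\lim_{n\to\infty}\frac{\log^+|f^n(x)|}{d^n},\qquad
G(S):=\sum_{x\in S}G(x).$$
We always have $\log|f(x)|\le d\max\{\rho,\log|x|\}$, with equality if $\log|x|>\rho$. It follows that the limit exists, that $G(f(x))=d\,G(x)$, and that
\begin{equation}\label{Green}
\left\{\begin{array}{ll}
G(x)=\log|x| & \hbox{if $\log|x|>\rho$,}\\[3pt]
0\le G(x)\le\rho & \hbox{if $\log|x|\le\rho$.}
\end{array}\right.
\end{equation}

Now let $K$ be the function field of a smooth connected projective curve over~$k$. For each closed point $v$ of the curve we embed $\bar K$ into a valued field $F_v$ over $k$ in such a way that $\log|c|_v=-\ord_v(c)$ for $c\in K^\times$. One can take for $F_v$ the field of Hahn series over $k$ with real exponents. The product formula reads $\sum_v\log|c|_v=0$. For a normalized $f\in K[z]$ we obtain $\rho_v$ and $G_v$ as above.

\begin{Def}\label{HeightDef}
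The \emph{height} of $f$ is $h(f):=\sum_v\rho_v$. The \emph{total height} of a finite $\Gal(\bar K/K)$-stable subset $S\subset\bar K$ is $H(S):=\sum_vG_v(S)$.
\end{Def}

Both sums have only finitely many non-zero terms. We have $h(f)>0$ if and only if some $c_i$ is not in~$k$. The number $H(S)$ is the sum of the canonical heights of the elements of~$S$, and it vanishes if all of them are preperiodic. Here is a more general source of sets of bounded total height. For a non-zero polynomial $P$ over $K$ let $\|P\|_v$ be the largest absolute value of a coefficient at~$v$, and set $h(P):=\sum_v\log\|P\|_v$.

\begin{Prop}\label{HeightBound}
Consider $P\in K[X_1,\ldots,X_s]$ and integers $n_1,\ldots,n_s\ge0$ such that $Q(z):=P(f^{n_1}(z),\ldots,f^{n_s}(z))$ is non-zero. Then the set $S$ of zeros of $Q$ satisfies
$$H(S)\ \le\ h(P)+\deg(P)\cdot h(f).$$
\end{Prop}

\begin{Proof}
Write $Q=q\prod_i(z-x_i)$, and fix $v$ and an integer $J\ge n_1,\ldots,n_s$. As $k$ is infinite, there is $w\in k^\times$ with $|f^J(x_i)-w|_v=\max\{1,|f^J(x_i)|_v\}$ for all~$i$. Letting $y$ run through the $d^J$ zeros of $f^J-w$, with multiplicities, we have
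$$\prod_yQ(y)\ =\ \pm\,q^{d^J}\prod_i\bigl(f^J(x_i)-w\bigr).$$
For $n\le J$ we have $G_v(f^n(y))\le G_v(w)\le\rho_v$, and hence $\log|f^n(y)|_v\le\rho_v$ by (\ref{Green}). Thus $\log|Q(y)|_v\le\log\|P\|_v+\deg(P)\rho_v$. Taking logarithms of absolute values, dividing by~$d^J$, and letting $J\to\infty$ we obtain
$$\log|q|_v+G_v(S)\ \le\ \log\|P\|_v+\deg(P)\rho_v.$$
The proposition follows by summing over~$v$.
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The number of Galois orbits}
\label{Orbits}

\begin{Thm}\label{Main}
Let $K$ be as in Section \ref{Heights}, and let $f\in K[z]$ be normalized with $h(f)>0$. Let $S\subset\bar K$ be a non-empty finite Galois stable subset, and set
$$r\ :=\ \Bigl\lfloor 4\cdot10^5\,d^6\Bigl(d+\frac{H(S)}{h(f)}\Bigr)^{\!2}\Bigr\rfloor.$$
Then the number of $\Gal(\bar K/K)$-orbits in $S$ is at most
$$\bigl(1+2d\,h(f)+2H(S)\bigr)\cdot\bigl(16d^4(4+\log_d|S|)\bigr)^r.$$
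\end{Thm}

The proof occupies Sections \ref{Discs} to \ref{ProofMain}. In this section we apply the theorem to more general ground fields.

\medskip
Let $k_0$ be any field of characteristic zero and $L$ a finitely generated extension of~$k_0$. Let $f\in L[z]$ have degree $d$ and be \emph{non-isotrivial}, that is, not affinely conjugate over $\bar L$ to a polynomial whose coefficients are algebraic over~$k_0$. For $k_0=\BC$ this is a non-trivial algebraic family of complex polynomials over a base of any dimension. For $k_0=\BQ$ it is a single polynomial with transcendental moduli. We set
$$\kappa\ :=\ 4\cdot10^5\,d^8.$$

\begin{Lem}\label{Reduce}
There is a field $K$ as in Section \ref{Heights}, with $L\subset K\subset\bar L$, over which $f$ is affinely conjugate to a normalized polynomial of positive height.
\end{Lem}

\begin{Proof}
Normalize $f$ over a finite extension $L'$ of~$L$. Some coefficient $c$ of the result is transcendental over~$k_0$. Extend it to a transcendence basis $c,t_2,\ldots,t_n$ of $L'$ over~$k_0$, and let $k$ be the algebraic closure of $k_0(t_2,\ldots,t_n)$ in~$\bar L$. Then $K:=kL'$ is finite over $k(c)$, and $c\notin k$.
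\end{Proof}

Every $\Gal(\bar L/L)$-orbit is a union of $\Gal(\bar L/K)$-orbits. So Theorem \ref{Main} also bounds the number of orbits over~$L$. In particular there is a constant $C_0$, depending only on $L$ and~$f$, such that every non-empty finite Galois stable set $S$ of preperiodic points satisfies
\begin{equation}\label{PreperBound}
\bigl|S/\Gal(\bar L/L)\bigr|\ \le\ C_0\,(1+\log|S|)^\kappa.
\end{equation}

\begin{Cor}\label{Count}
There is a constant $C$ such that for every $D\ge d$ the set $S_D$ of preperiodic points $x\in\bar L$ with $[L(x):L]\le D$ has the following properties:
\begin{enumerate}
\item[(a)] It consists of at most $C(\log D)^\kappa$ Galois orbits.
\item[(b)] We have $D/d^2\le|S_D|\le C\,D(\log D)^\kappa$.
\end{enumerate}
\end{Cor}

\begin{Proof}
If $S_D$ contains $R\ge1$ distinct orbits, applying (\ref{PreperBound}) to their union yields $R\le C_0(1+\log RD)^\kappa$. In the case $R\le D$ this gives $R\le C_0(1+2\log D)^\kappa$. In the case $R>D$ it gives $R\le C_0(1+2\log R)^\kappa$, which bounds $R$ independently of~$D$. This proves (a) and the upper bound in (b).

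For the lower bound choose $n\ge1$ with $d^n\le D<d^{n+1}$. All zeros of $f^n(z)-z$ lie in~$S_D$. By Proposition \ref{ManyZeros} below, applied at a place with $\rho_v>0$, there are more than $d^{n-1}$ of them.
\end{Proof}

\begin{Cor}\label{Factors}
There is a constant $C$ such that for all $n>m\ge0$ we have:
\begin{enumerate}
\item[(a)] The polynomial $f^n(z)-f^m(z)$ has at most $Cn^\kappa$ distinct irreducible factors over~$L$.
\item[(b)] Among the distinct zeros of $f^n(z)-z$, the proportion of those of degree less than $d^n/n^{\kappa+1}$ over $L$ is at most $Cd/n$.
\end{enumerate}
\end{Cor}

\begin{Proof}
Assertion (a) is (\ref{PreperBound}) for a set with at most $d^n$ elements. By (a) at most $Cd^n/n$ zeros have degree less than $d^n/n^{\kappa+1}$, so (b) follows from Proposition \ref{ManyZeros}.
\end{Proof}

\begin{Cor}\label{Lacunary}
For every $P\in L[X_1,\ldots,X_s]$ there is a constant $C$ such that, for all $n\ge1$ and $0\le n_1,\ldots,n_s\le n$, the polynomial $P(f^{n_1}(z),\ldots,f^{n_s}(z))$ is either zero or has at most $Cn^C$ distinct irreducible factors over~$L$.
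\end{Cor}

\begin{Proof}
The conjugation in Lemma \ref{Reduce} changes $P$ by a substitution that is independent of the~$n_i$. The set of zeros has at most $\deg(P)d^n$ elements, and its total height is bounded by Proposition \ref{HeightBound}. Now apply Theorem \ref{Main}.
\end{Proof}

\begin{Rem}\label{Exponent}
\rm We have not tried to optimize~$\kappa$. It cannot be taken smaller than $2$ in Corollary \ref{Count} (a). Indeed, the polynomial $z^2+c$ over $\BC(c)$ has points of every exact preperiod $m\ge0$ and period $n\ge1$. These have degree at most $2^{m+n}$, and different pairs $(m,n)$ belong to different Galois orbits.
\end{Rem}

\begin{Rem}\label{Hypotheses}
\rm None of the hypotheses can simply be omitted. The isotrivial polynomial $z^d$ over $\BQ$ has $\gg D^2$ preperiodic points of degree at most~$D$, namely the roots of unity of order at most~$D$. A Latt\`es map attached to the Legendre family is non-isotrivial but not a polynomial, and the torsion points of order at most $\sqrt D$ provide $\gg D^{3/2}$ such points. In characteristic $p$ the polynomial $z^p+tz$ over $\BF_p(t)$ has $\gg D^2$ of them, coming from the torsion of the Carlitz module.
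\end{Rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\bigskip\bigskip
\noindent{\bf\Large Part II: Power sums}
\bigskip

In Sections \ref{Discs} to \ref{Estimate} we work over a fixed valued field $F$ over~$k$. We return to the global situation in Section \ref{ProofMain}. For a real number $x$ we write $x^\pm:=\max\{\pm x,0\}$.

\section{Differentials with constant residues}
\label{Discs}

All discs in $F$ are assumed to have positive radius. The \emph{residue classes} of a closed disc $E$ are the open discs of radius $\rad(E)$ contained in~$E$. The Gauss norm $|\cdot|_E$ is the absolute value on $F(z)$ which extends that of $F$ and satisfies $|z-x|_E=\max\{\rad(E),|b-x|\}$ for any $b\in E$. On polynomials it is the maximum of the absolute value over~$E$.

For $\phi\in F(z)^\times$ and an open or closed disc $Z$, let $\deg_Z(\phi)$ be the number of zeros minus the number of poles of $\phi$ in~$Z$, counted with multiplicities. We will use the following two standard facts, which can be checked on linear factors.

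First, let $E$ vary among the closed discs around a fixed point~$b$. Then $\log|\phi|_E$ is a continuous piecewise affine function of $\log\rad(E)$ with finitely many pieces. Its right slope is $\deg_E(\phi)$, and its left slope is $\deg_U(\phi)$ for the residue class $U$ containing~$b$.

Second, let $E$ be the closed unit disc. Then any $\phi$ with $|\phi|_E\le1$ has a reduction~$\bar\phi$, which is a rational function over the residue field. If $|\phi|_E=1$, then $\bar\phi$ is non-zero, has order $\deg_U(\phi)$ at the point corresponding to a residue class~$U$, and has order $-\deg_E(\phi)$ at~$\infty$.

\medskip
Now fix a finite subset $S\subset F$ and a function $a\colon S\to k$ which is not identically zero, and set
$$A(z)\ :=\ \sum_{x\in S}\frac{a(x)}{z-x}.$$
For any closed disc $E$ and any open or closed disc $Z$ we define
\begin{equation}\label{UEDef}
u(E):=-\log\bigl(\rad(E)\cdot|A|_E\bigr)
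\qquad\hbox{and}\qquad
e(Z):=-1-\deg_Z(A).
\end{equation}
These depend only on the differential $A\,dz$ and not on the affine coordinate. As a function of $\log\rad(E)$, the quantity $u(E)$ has right slope $e(E)$ and left slope $e(U)$, with $U$ as above. Since $|a(x)|\le1$ and $|z-x|_E\ge\rad(E)$, and since all poles of $A$ are simple, we have
\begin{equation}\label{UEBounds}
u(E)\ge0\qquad\hbox{and}\qquad e(Z)\le|S\cap Z|-1.
\end{equation}

\begin{Prop}\label{Conserve}
Let $E$ be a closed disc with $e(E)>0$, and let $U$ run through its residue classes.
\begin{enumerate}
\item[(a)] If $u(E)>0$, then $e(E)\le\sum_Ue(U)^+$.
\item[(b)] If $u(E)=0$, then $e(U)\le0$ for all~$U$, and at least $e(E)+1$ residue classes meet~$S$.
\end{enumerate}
\end{Prop}

\begin{Proof}
In (b) the left slopes $e(U)$ are $\le0$, because $u$ is nowhere negative. In the identity $e(E)+1=\sum_U(e(U)+1)$ every term on the right is therefore $\le1$, and by (\ref{UEBounds}) it is $\le0$ unless $U$ meets~$S$. This proves (b).

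For (a) we may assume that $E$ is the unit disc. Choose $\gamma\in F$ with $|\gamma|=|A|_E<1$, and let $\phi\not=0$ be the reduction of $A/\gamma$. We claim that $\phi$ has residue zero at every finite point. At a residue class that does not meet $S$ it has no pole at all. So consider a class $U$ with $n:=|S\cap U|\ge1$, corresponding to a point $\bar b$ of the residue field, and write
$$A_U\ :=\ \sum_{x\in S\cap U}\frac{a(x)}{z-x}\ =\ \frac{P(z)}{\prod_{x\in S\cap U}(z-x)}$$
with $\deg(P)<n$. Suppose that $|A_U|_E=|\gamma'|>|\gamma|$ for some $\gamma'\in F$. Then $A_U/\gamma'$ and $(A_U-A)/\gamma'$ have the same non-zero reduction. The first reduction is a non-zero polynomial of degree $<n$ divided by $(z-\bar b)^n$, so it has a pole at~$\bar b$. The second has none, because $A_U-A$ has no pole in~$U$. This contradiction shows that $|A_U|_E\le|\gamma|$.

Thus all coefficients of $P$ have absolute value $\le|\gamma|<1$. The coefficient of $z^{n-1}$ is $\sum_{x\in S\cap U}a(x)$, which lies in~$k$, so it must be zero. The reduction of $A_U/\gamma$ is therefore a polynomial of degree $\le n-2$ divided by $(z-\bar b)^n$, and has residue zero at~$\bar b$. As the reduction of $(A-A_U)/\gamma$ has no pole at~$\bar b$, the claim follows.

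The function $\phi$ vanishes to order $e(E)+1\ge2$ at~$\infty$. Since the residue characteristic is zero, the claim implies that $\phi=g'$ for a rational function $g$ with $g(\infty)=0$. This $g$ has a zero of order $e(E)$ at~$\infty$, a pole of order $e(U)$ for each $U$ with $e(U)>0$, and no other poles. Hence $e(E)\le\deg(g)=\sum_Ue(U)^+$.
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The tree of a polynomial with bad reduction}
\label{Tree}

In this section and the next we fix a normalized $f\in F[z]$ with $\rho>0$ and an integer $J\ge1$, and we set $\epsilon:=\rho/d^J$. Let $Y$ be the family of the $d^J$ zeros of~$f^J$, repeated according to their multiplicities. The \emph{mass} of a disc $Z$ is the proportion $\mu(Z):=d^{-J}\deg_Z(f^J)$ of $Y$ that lies in~$Z$.

For any non-constant polynomial~$Q$, any zero $y$ of~$Q$, and any $R>0$, there is a unique closed disc $E\ni y$ with $|Q|_E=R$. These discs are precisely the maximal closed discs contained in $\{x\in F:|Q(x)|\le R\}$, and they cover this set. Indeed, if $x$ is not a zero and $y$ is a zero nearest to~$x$, then $|Q(x)|$ is the Gauss norm of $Q$ on the closed disc of radius $|x-y|$ around~$y$.

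\begin{Def}\label{LevelDef}
For $y\in Y$ and $t\ge\epsilon$ let $E_t(y)$ be the closed disc $E\ni y$ with $\log|f^J|_E=d^Jt$. Such a disc is called a \emph{level disc}, and $t(E):=t$ is its \emph{level}. If $t(E)>\epsilon$, a residue class $U$ of $E$ is called \emph{inner} if $\mu(U)>0$, and \emph{outer} otherwise.
\end{Def}

The level discs form a tree under inclusion. Those of a given level are pairwise disjoint and have total mass~$1$. The function $t\mapsto\log\rad(E_t(y))$ is continuous, increasing, and piecewise affine. Its right slope is $1/\mu(E_t(y))$, and for $t>\epsilon$ its left slope is $1/\mu(U)$ for the residue class $U\ni y$.

\begin{Lem}\label{LevelBasic}
Let $E$ be a level disc of level~$t$.
\begin{enumerate}
\item[(a)] If $t\ge\rho$, then $E=\{x\in F:\log|x|\le t\}$.
\item[(b)] If $0\le j\le J$ and $t\ge\rho/d^j$, then $\log|f^j|_E=d^jt$, and $d^j\mu(E)=\deg_E(f^j)$ is a positive integer.
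\item[(c)] If $t>\epsilon$, then $G(x)=t$ for every $x$ in an outer class of~$E$.
\item[(d)] If $t>\epsilon$, then $E$ has at most $1+d\rho\,\mu(E)/t$ inner classes.
\end{enumerate}
\end{Lem}

\begin{Proof}
Whenever $d^jt\ge\rho$, it follows from (\ref{Green}) that
\begin{equation}\label{Sublevel}
\{x\in F:G(x)\le t\}\ =\ \{x\in F:\log|f^j(x)|\le d^jt\}.
\end{equation}
The case $j=J$ shows that the level discs of level $t$ are the maximal closed discs in this set. This proves (a) and the first equation in (b). That equation also holds for all larger level discs, so the second follows by comparing the right slopes of $\log|f^j|_E$ and $\log|f^J|_E$. On an outer class we have $\log|f^J(x)|=\log|f^J|_E=d^Jt>\rho$, which proves (c).

In (d), if $t>\rho$, there is only one inner class by (a). Otherwise choose $1\le j\le J$ with $\rho/d^j<t\le\rho/d^{j-1}$. Every inner class contains a level disc of level $\rho/d^j$, which has mass $\ge d^{-j}$ by (b). So there are at most $d^j\mu(E)\le d\rho\,\mu(E)/t$ inner classes.
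\end{Proof}

The degrees $\deg_E(f^j)$ can be very large when some critical points have bounded orbits. The next result shows that they are nevertheless small on a definite part of each level.

\begin{Prop}\label{SmallDegree}
Let $1\le j\le J$ and $\rho/d^j\le t<\rho/d^{j-1}$.
\begin{enumerate}
\item[(a)] There are more than $d^{j-1}$ level discs of level~$t$.
\item[(b)] Those among them with $d^j\mu(E)\le2d$ have total mass at least $1/2d$.
\end{enumerate}
\end{Prop}

\begin{Proof}
We first find a critical point $c$ of $f$ with $\log|f(c)|=d\rho$. Choose $\gamma\in F$ with $\log|\gamma|=\rho$. Then $g(z):=\gamma^{-d}f(\gamma z)$ has integral coefficients, and its reduction $\bar g$ is normalized and different from~$z^d$. So $\bar g$ has at least two distinct zeros, and its zeros account for at most $d-2$ of the $d-1$ zeros of~$\bar g'$. Lift one of the remaining zeros of $\bar g'$ to a zero $c'$ of~$g'$. Then $|g(c')|=1$, and $c:=\gamma c'$ has the required property.

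Now let $n$ be the number of level discs of level~$t$. On any such disc~$E$, a suitable multiple of $f^j$ reduces in a suitable coordinate to a polynomial of degree $\deg_E(f^j)\ge1$. As the residue characteristic is zero, the derivative $(f^j)'$ has exactly $\deg_E(f^j)-1$ zeros in~$E$. Summing over $E$ we find that it has $d^j-n$ zeros in the set (\ref{Sublevel}), and hence $n-1$ zeros outside. On the other hand $(f^j)'$ is divisible by $f^{j-1}(z)-c$, and at every zero of this factor we have $\log|f^j|=d\rho>d^jt$. Thus $n-1\ge d^{j-1}$, proving (a).

The integers $d^j\mu(E)$ add up to~$d^j$, so at most $d^{j-1}/2$ of them exceed~$2d$. By (a) at least $d^{j-1}/2$ discs remain, and each has mass $\ge d^{-j}$. This proves (b).
\end{Proof}

\begin{Prop}\label{ManyZeros}
For every $n\ge1$ the polynomial $f^n(z)-z$ has more than $d^{n-1}$ distinct zeros.
\end{Prop}

\begin{Proof}
Take $J=n$ and $\rho/d^n<t<\rho/d^{n-1}$. For each level disc $E$ of level $t$ we have $\log|z|_E\le\rho<\log|f^n|_E$, and hence $\deg_E(f^n(z)-z)=\deg_E(f^n)>0$. Now use Proposition \ref{SmallDegree} (a).
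\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The flow associated to a differential}
\label{Flow}

Let $S$, $a$, and $A$ be as in Section \ref{Discs}, and consider the power sums
$$m_n\ :=\ \sum_{x\in S}a(x)\,x^n\qquad(n\ge0).$$
By the Vandermonde determinant there is a least $N$ with $m_N\not=0$, and $N<|S|$. In this section we assume that $N\ge1$. Since $A=\sum_nm_nz^{-n-1}$ near~$\infty$, Lemma \ref{LevelBasic} (a) shows that the level disc $E$ of any sufficiently large level $t$ satisfies
\begin{equation}\label{Top}
e(E)=N\qquad\hbox{and}\qquad u(E)=Nt-\log|m_N|.
\end{equation}
We regard $e$ as a flow which enters the tree from $\infty$ with strength~$N$, and we follow it downwards for as long as it stays positive.

\begin{Def}\label{ActiveDef}
A level disc $E$ is \emph{active} if $e(E')>0$ for all level discs $E'\supseteq E$.
\end{Def}

For $y\in Y$ the function $t\mapsto e(E_t(y))$ is a right continuous step function. So the set of $t$ for which $E_t(y)$ is active has the form $[\tau(y),\infty)$ with $\tau(y)\ge\epsilon$. For $t\ge\epsilon$ we define
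$$w_y(t)\ :=\ u\bigl(E_{\max\{t,\tau(y)\}}(y)\bigr).$$
This is a non-negative continuous piecewise affine function with finitely many pieces, and its value at $t$ depends only on the disc $E:=E_t(y)$. If $E$ is not active, the function is constant near~$t$. If $E$ is active, its right slope and, for $t>\epsilon$, its left slope are
\begin{equation}\label{Slopes}
w_y'(t+)=\frac{e(E)}{\mu(E)}\qquad\hbox{and}\qquad w_y'(t-)=\frac{e(U)^+}{\mu(U)},
\end{equation}
where $U$ is the residue class of $E$ containing~$y$. For the second formula note that $e(E_{t'}(y))=e(U)$ for $t'$ slightly less than~$t$, so that $E_{t'}(y)$ is active if and only if $e(U)>0$.

\begin{Def}\label{LossDef}
The \emph{loss} at a level disc $E$ of level $t>\epsilon$ is
$$\ell(E)\ :=\ d^{-J}\sum_{y\in Y\cap E}\bigl(w_y'(t+)-w_y'(t-)\bigr).$$
\end{Def}

The loss is non-zero for only finitely many~$E$, all of which are active. For active $E$ the formulas (\ref{Slopes}) give
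\begin{equation}\label{LossFormula}
\ell(E)\ =\ e(E)-\sum_{U\ \rm inner}e(U)^+.
\end{equation}
The loss can be negative. Its positive part is controlled independently of~$N$:

\begin{Prop}\label{LossBound}
We have $\sum_Et(E)\,\ell(E)^+\le d\rho+G(S)$.
\end{Prop}

\begin{Proof}
For an active disc $E$ of level $>\epsilon$ let $\nu(E)$ be the number of points of $S$ in its outer classes. By Lemma \ref{LevelBasic} (c) any such point $x$ satisfies $G(x)=t(E)$, so it is counted for at most one~$E$. Therefore
\begin{equation}\label{Escapes}
\sum_Et(E)\,\nu(E)\ \le\ G(S).
\end{equation}
If $u(E)>0$, then (\ref{LossFormula}), Proposition \ref{Conserve} (a) and (\ref{UEBounds}) show that
$$\ell(E)\ \le\ \sum_{U\ \rm outer}e(U)^+\ \le\ \nu(E).$$
If $u(E)=0$, then Proposition \ref{Conserve} (b) and Lemma \ref{LevelBasic} (d) show that
$$\ell(E)\ =\ e(E)\ \le\ \nu(E)+d\rho\,\mu(E)/t(E).$$
In this second case all residue classes of $E$ have $e(U)\le0$, so no level disc strictly inside $E$ is active. The active discs with $u(E)=0$ are thus pairwise disjoint and have total mass at most~$1$. The proposition follows by summing over $E$ and using (\ref{Escapes}).
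\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Estimating the first non-vanishing power sum}
\label{Estimate}

\begin{Def}\label{SigmaDef}
For integers $N,j\ge0$ let $\eta_j(N)$ be the distance from $N/d^j$ to the set of rational numbers with denominator at most~$2d$, and set
$$\sigma(N)\ :=\ \sum_{j\ge1}\eta_j(N)^2.$$
\end{Def}

The series converges, because $\eta_j(N)\le N/d^j$.

\begin{Thm}\label{Local}
Let $f\in F[z]$ be normalized, let $S\subset F$ be finite, and let $a\colon S\to k$ be not identically zero. Let $N\ge0$ be minimal such that $m_N=\sum_{x\in S}a(x)x^N\not=0$. Then
$$\log|m_N|\ \le\ 2d\rho+2G(S)-\frac{\rho}{46}\sqrt{\sigma(N)}.$$
\end{Thm}

\begin{Proof}
If $N=0$, then $m_N\in k^\times$ and $\sigma(N)=0$, and there is nothing to prove. So assume that $N\ge1$.

\medskip
{\bf Case 1:} $\rho=0$.\ \
Then $G(x)=\log^+|x|$ by (\ref{Green}). Recall that $N<|S|$, and let $x_1,\ldots,x_N$ be $N$ points of $S$ with the largest absolute values. As the lower power sums vanish, we have $m_N=\sum_{x\in S}a(x)\prod_i(x-x_i)$. Each term has absolute value at most $\prod_i|x_i|$. Hence $\log|m_N|\le G(S)$, which suffices.

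\medskip
{\bf Case 2:} $\rho>0$.\ \
Fix $J\ge1$ and use the notation of Sections \ref{Tree} and \ref{Flow}. For $y\in Y$ and $t\ge\epsilon$ set
$$\psi_y(t)\ :=\ w_y(t)-N(t-\epsilon).$$
Then $\psi_y(\epsilon)\ge0$, and by (\ref{Top}) the function $\psi_y$ is constant for large~$t$, with the value
$$\psi_\infty\ :=\ N\epsilon-\log|m_N|.$$
For a level disc $E$ let $\psi(E)$ denote the common value of $\psi_y(t(E))$ for $y\in Y\cap E$. We write $\langle\,\cdot\,\rangle$ for the average over $y\in Y$.

For any smooth function $\Phi$ on $\BR$ and any $s\ge\epsilon$, integrate the derivative of $\Phi\circ\psi_y$ over $[s,\infty)$ by parts and then average over~$y$. Each jump of the derivative at a level $t$ appears with the weight $t-s$, so by Definition \ref{LossDef} we obtain
\begin{equation}\label{Taylor}
\begin{aligned}
\bigl\langle\Phi(\psi_y(s))\bigr\rangle\ =\ \Phi(\psi_\infty)
&+\int_s^\infty(t-s)\,\bigl\langle\Phi''(\psi_y(t))\,\psi_y'(t)^2\bigr\rangle\,dt\\
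&+\sum_{t(E)>s}\bigl(t(E)-s\bigr)\,\Phi'(\psi(E))\,\ell(E).
\end{aligned}
\end{equation}
We apply this identity to two functions~$\Phi$.

First take $\Phi(x)=x$ and $s=\epsilon$. With $V_\pm:=\sum_E(t(E)-\epsilon)\,\ell(E)^\pm$ we get
$$0\ \le\ \langle\psi_y(\epsilon)\rangle\ =\ \psi_\infty+V_+-V_-.$$
By Proposition \ref{LossBound} we have $V_+\le M:=d\rho+G(S)$, and hence $\psi_\infty\ge-M$. Setting $V:=V_++V_-$ and $\Lambda:=\psi_\infty+2M$, it follows that $\Lambda\ge M>0$ and that
\begin{equation}\label{Variation}
\langle\psi_y(\epsilon)\rangle+V\ =\ \psi_\infty+2V_+\ \le\ \Lambda.
\end{equation}

Next set $\lambda:=8d\Lambda$ and take $\Phi(x):=\sqrt{x^2+\lambda^2}-\lambda$. This function satisfies
$$0\le\Phi(x)\le|x|,\qquad|\Phi'(x)|\le1,\qquad\Phi''(x)=\frac{\lambda^2}{(\Phi(x)+\lambda)^3}.$$
Let $I(s)$ denote the integral in (\ref{Taylor}). Then $0\le I(s)\le I(\epsilon)$, and the sum in (\ref{Taylor}) has absolute value at most~$V$. For $s=\epsilon$ we deduce with (\ref{Variation}) that
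\begin{equation}\label{Energy}
\Phi(\psi_\infty)+I(\epsilon)\ \le\ \langle\psi_y(\epsilon)\rangle+V\ \le\ \Lambda.
\end{equation}
Inserting this into (\ref{Taylor}) for arbitrary $s\ge\epsilon$ yields $\langle\Phi(\psi_y(s))\rangle\le\Lambda+V\le2\Lambda$. For each $s$ the proportion of $y\in Y$ with $\Phi(\psi_y(s))>\lambda$ is therefore at most $2\Lambda/\lambda=1/4d$. For all other $y$ we have $\Phi''(\psi_y(s))\ge1/8\lambda$.

Now we bound $I(\epsilon)$ from below. Let $1\le j\le J$ and $\rho/d^j\le t<\rho/d^{j-1}$. By Proposition \ref{SmallDegree} (b), for a proportion at least $1/2d$ of all $y$ the positive integer $\delta:=d^j\mu(E_t(y))$ is at most~$2d$. For these $y$ the slope $w_y'(t+)$ is an integral multiple of $d^j/\delta$, because it is either zero or given by (\ref{Slopes}). Hence
$$|\psi_y'(t+)|\ =\ |w_y'(t+)-N|\ \ge\ d^j\eta_j(N).$$
For a proportion at least $1/2d-1/4d=1/4d$ of all $y$ this inequality and $\Phi''(\psi_y(t))\ge1/8\lambda$ hold together. Outside a finite set of values of $t$ we thus have
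$$\bigl\langle\Phi''(\psi_y(t))\,\psi_y'(t)^2\bigr\rangle\ \ge\ \frac1{4d}\cdot\frac{d^{2j}\eta_j(N)^2}{8\lambda}\ =\ \frac{d^{2j}\eta_j(N)^2}{256\,d^2\Lambda}.$$
Since $\epsilon\le\rho/d^j$, we also have
$$\int_{\rho/d^j}^{\rho/d^{j-1}}(t-\epsilon)\,dt\ \ge\ \frac{(d-1)^2\rho^2}{2\,d^{2j}}\ \ge\ \frac{d^2\rho^2}{8\,d^{2j}}.$$
Summing over $j$ and using (\ref{Energy}) we conclude that
$$\Lambda\ \ge\ I(\epsilon)\ \ge\ \frac{\rho^2}{2048\,\Lambda}\sum_{j=1}^J\eta_j(N)^2.$$
As $2048<46^2$, this implies that
$$\frac{N\rho}{d^J}-\log|m_N|+2d\rho+2G(S)\ =\ \Lambda\ \ge\ \frac{\rho}{46}\Bigl(\sum_{j=1}^J\eta_j(N)^2\Bigr)^{1/2}.$$
The theorem follows by letting $J\to\infty$.
\end{Proof}

\begin{Ex}\label{QuadEx}
\rm Let $f=z^2+c$ and $n\ge1$, and let $a(x)$ be the order at $x$ of the rational function
$$\frac{f^n(z)-z}{f^n(z)+z}\ =\ 1-2z^{1-2^n}+\ldots,$$
whose zeros and poles are preperiodic. Then $A$ is its logarithmic derivative, so that $N=2^n-1$ and $m_N=2N$. Thus $|m_N|=1$ occurs for arbitrarily large~$N$. In accordance with the theorem, $\sigma(2^n-1)$ is bounded, because $\eta_j(2^n-1)$ is at most $2^{-j}$ for $j\le n$ and at most $2^{n-j}$ for $j>n$.
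\end{Ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{Main}}
\label{ProofMain}

We first show that there are few integers with a given bound on~$\sigma$.

\begin{Lem}\label{Digits}
Consider real numbers $X\ge1$ and $\Sigma\ge0$ and an integer $r\ge\lfloor36\,d^6\Sigma\rfloor$. Then the number of integers $0\le N\le X$ with $\sigma(N)\le\Sigma$ is at most $\bigl(16d^4(4+\log_dX)\bigr)^r$.
\end{Lem}

\begin{Proof}
Fix such an $N$ and abbreviate $\eta_j:=\eta_j(N)$. For each $j\ge0$ choose a fraction $\alpha_j$ with denominator at most $2d$ such that $|N/d^j-\alpha_j|=\eta_j$. Then $\eta_j\le1/4d$ for all~$j$, while $\eta_0=0$ and $\alpha_0=N$. Moreover $\alpha_j=0$ whenever $d^j>4dX$. With $\beta_j:=\alpha_j-d\alpha_{j+1}$ we therefore have
$$N\ =\ \sum_{0\le j\le3+\log_dX}\beta_j\,d^j.$$
Each $\beta_j$ has denominator at most $4d^2$ and satisfies $|\beta_j|\le\eta_j+d\eta_{j+1}<1/2$. So it lies in a fixed set of at most $16d^4$ rational numbers, which includes~$0$. By Minkowski's inequality we have $\sum_j\beta_j^2\le(d+1)^2\Sigma$. Since every non-zero $\beta_j$ has absolute value at least $1/4d^2$, the number of non-zero $\beta_j$ is at most $16d^4(d+1)^2\Sigma\le36\,d^6\Sigma$, and hence at most~$r$. Allowing zero terms, we can thus write $N$ as a sum of exactly $r$ terms $\beta d^j$, and for each term there are at most $16d^4(4+\log_dX)$ choices.
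\end{Proof}

Now let $K$, $f$, $S$, and $r$ be as in Theorem \ref{Main}. Let $W$ be the $k$-vector space of all $\Gal(\bar K/K)$-invariant functions $a\colon S\to k$. Its dimension is the number of Galois orbits in~$S$. For $a\in W$ the power sums $m_n(a):=\sum_{x\in S}a(x)x^n$ are Galois invariant and hence lie in~$K$. Set
$$W_N\ :=\ \{a\in W: m_n(a)=0\ \hbox{for all}\ 0\le n<N\}.$$
Then $W=W_0\supset W_1\supset\ldots\supset W_{|S|}=0$, and $m_N$ induces an injective $k$-linear map $W_N/W_{N+1}\to K$. For any $a\in W_N\smallsetminus W_{N+1}$ and any~$v$, Theorem \ref{Local} over $F_v$ shows that
\begin{equation}\label{AtV}
\log|m_N(a)|_v\ \le\ 2d\rho_v+2G_v(S)-\frac{\rho_v}{46}\sqrt{\sigma(N)}.
\end{equation}
We use this inequality in two ways.

Omitting its last term, we see that $m_N(a)$ lies in the Riemann-Roch space of the effective divisor $\sum_v\lfloor2d\rho_v+2G_v(S)\rfloor\cdot v$. The dimension of this space is at most one more than the degree of the divisor. Therefore
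\begin{equation}\label{Step}
\dim_k(W_N/W_{N+1})\ \le\ 1+2d\,h(f)+2H(S).
\end{equation}
Summing (\ref{AtV}) over $v$ instead, and applying the product formula to $m_N(a)\in K^\times$, we obtain $h(f)\sqrt{\sigma(N)}\le92\,(d\,h(f)+H(S))$. As $h(f)>0$, it follows that $W_N\not=W_{N+1}$ is possible only if
$$\sigma(N)\ \le\ \Sigma\ :=\ 92^2\Bigl(d+\frac{H(S)}{h(f)}\Bigr)^{\!2}.$$
Since $36\cdot92^2<4\cdot10^5$, we have $r\ge\lfloor36\,d^6\Sigma\rfloor$. By Lemma \ref{Digits} with $X=|S|$ there are thus at most $\bigl(16d^4(4+\log_d|S|)\bigr)^r$ indices $N$ with $W_N\not=W_{N+1}$. Together with (\ref{Step}) this gives the required bound for $\dim_kW$, and Theorem \ref{Main} is proved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
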